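\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\renewcommand\AA{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\kk{\mathbf{k}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cU{\mathcal{U}}
\newcommand\fm{\mathfrak{m}}

\begin{document}

\title{Rational Curves on Complete Intersections over Finite Fields}
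\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth complete intersection in quadratically many variables, over any finite field of characteristic at least twice the degrees, has rational curves defined over that field through every finite set of points outside a proper closed subset. The same holds for general hypersurfaces in each fixed characteristic. The size of the field plays no role. The construction also gives affine lines on log Fano complete intersections, and Zariski density of rational and integral points over $\FF_q(t)$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{The background and main results}

A Fano variety carries many rational curves over the algebraic closure of its ground field. For arithmetic purposes one needs curves defined over the ground field itself. We use the following terms.

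\begin{definition}
Let $X$ be a projective variety over a finite field $\FF_q$.
\begin{enumerate}
\item $X$ is \emph{separably rationally connected} (SRC) if, over $\overline{\FF}_q$, its smooth locus contains a \emph{very free} curve, that is, a rational curve on which $T_X$ is ample.
\item $X$ has \emph{interpolation} on an open subset $X^\circ$ if, for every reduced finite subscheme $S\subset\PP^1_{\FF_q}$, every $\FF_q$-morphism $S\to X^\circ$ extends to an $\FF_q$-morphism $\PP^1\to X$.
\end{enumerate}
\end{definition}

Over an algebraically closed field, the following is known.
\begin{enumerate}
\item General Fano complete intersections are SRC in every characteristic, and general log Fano complete intersections with tame boundary are separably $\AA^1$-connected \cite{CZ}. Not every smooth Fano variety is SRC \cite{WW}.
\item One very free curve on a smooth quasi-projective variety gives very free curves through any finite set of points \cite{XX}.
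\end{enumerate}

Over a finite field, the available results need either a large field, a small degree, or a great many variables.
\begin{enumerate}
\item Koll\'ar and Szab\'o \cite{KS} find a rational curve over $\FF_q$ through a reduced finite subscheme $S$ of a smooth projective SRC variety, once $q$ exceeds a bound depending on $\deg X$, $\dim X$ and $\deg S$. For cubic hypersurfaces, see also \cite{Kollar}.
\item The circle method with Weyl differencing \cite{Lee} works for every $q$ of characteristic larger than the degree $d$. It needs a number of variables exponential in $d$.
\item Sawin \cite{Sawin} and Hase-Liu \cite{HL} use bounds for complete exponential sums instead, and \cite{HL} reaches quadratically many variables. Such bounds lose a factor $d-1$ for each variable, so they give no saving when $q\le(d-1)^2$.
\end{enumerate}
Where they apply, the analytic methods give asymptotic formulas, which we do not. Our concern is the following.

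\begin{question}\label{q:main}
Does the theorem of Koll\'ar and Szab\'o hold with no lower bound on $q$?
\end{question}

\begin{notation}
Throughout, $\FF_q$ has characteristic $p$ and algebraic closure $\kk$. We fix degrees $d_1,\dots,d_r\ge2$, and put
\[
d=\max_i d_i,\qquad \Delta=d_1^2+\dots+d_r^2.
\]
Thus $r\le\Delta/4$ and $\sum d_i\le\Delta/2$. When $p\ge d$ we also put $\rho=(p-1)/(p-d+1)$. Then $\rho\ge1$, and $\rho\le 2$ if $p\ge2d-3$.
\end{notation}

\begin{thm}\label{thm:main}
Let $X\subset\PP^n$ be a $(d_1,\dots,d_r)$-complete intersection over $\FF_q$. Assume one of the following:
\begin{enumerate}
\item $X$ is smooth, $p\ge d$, and $n\ge9\rho^2\Delta$;
\item $X$ is general, $p$ is arbitrary, and $n\ge120\,p\,r\,\Delta$.
\end{enumerate}
Then there is a closed subset $B\subsetneq X$ such that $X$ has interpolation on $X\smallsetminus B$. The extension of a morphism $S\to X\smallsetminus B$, with $S$ nonempty, can be chosen of degree less than $3\deg S$. In case (1), $\dim B<9\rho^2\Delta$.
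\end{thm}

For example, (1) covers every smooth hypersurface with $p\ge2d$ and $n\ge36d^2$, and (2) covers general hypersurfaces over $\FF_2$ with $n\ge240d^2$. Here \emph{general} means that the equations lie in a dense open subset of the parameter space. This subset is defined over $\FF_p$, does not depend on $q$, and has an $\FF_p$-point.

\begin{corollary}\label{cor:dense}
Let $X$ be as in Theorem \ref{thm:main}. Every finite set of closed points of $X\smallsetminus B$ lies in the image of an $\FF_q$-morphism $\PP^1\to X$. Moreover, $X(L)$ is Zariski dense for every infinite field $L\supset\FF_q$, in particular for $L=\FF_q(t)$.
\end{corollary}

As in \cite{CZ}, the construction has a logarithmic version. We may even let the interior vary with $t$.

\begin{thm}\label{thm:log}
Let $f_1,\dots,f_r\in\FF_q[x_0,\dots,x_n]$ define a complete intersection as in Theorem \ref{thm:main}. Let
\[
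G_i=f_i+(\text{terms of lower degree in }x)\in\FF_q[t][x_0,\dots,x_n],
\]
with coefficients of degree at most $h$ in $t$, and let $\cU\subset\AA^1\times\AA^{n+1}$ be their zero locus. There is a closed subset $\cB\subset\cU$, containing no fiber of $\cU\to\AA^1$, with the following property. For every squarefree $g\in\FF_q[t]$, every solution modulo $g$ that avoids $\cB$ lifts to a solution in $\FF_q[t]^{n+1}$ of degree at most $\max(h,3\deg g-1)$.

The solutions in $\FF_q[t]^{n+1}$ are Zariski dense in the generic fiber of $\cU$.
\end{thm}

\begin{corollary}\label{cor:log}
Let $Y=\{f_1=\dots=f_{r-1}=0\}\subset\PP^n$, and suppose that the divisor $D=Y\cap\{f_r=0\}$ is as in Theorem \ref{thm:main}. Outside a proper closed subset, every finite set of closed points of $Y\smallsetminus D$ lies in the image of an $\FF_q$-morphism $\AA^1\to Y\smallsetminus D$.
\end{corollary}

If one asks only for the existence of an integral point, the exact range of the Tsen--Lang theorem suffices, in every characteristic.

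\begin{thm}\label{thm:exact}
Let $f_1,\dots,f_r$ be general forms over $\FF_q$, of degrees $d_1,\dots,d_r$, in at least $\Delta$ variables. Every system $G_i=f_i+(\text{terms of lower degree in }x)$ over $\FF_q[t]$, with coefficients of degree at most $h$, has a polynomial solution of degree at most $h$.
\end{thm}

\begin{remark}
These results fall short of a full answer to Question \ref{q:main}. They concern complete intersections in a quadratic range, not the whole Fano range, and they exclude the points of $B$. We do not prescribe jets, and we do not show that the curves are very free. The quadratic order is the limit of the method, see Remark \ref{rem:sharp}. It is also the order of the range in which de Jong and Starr prove rational simple connectedness \cite{dJS}.
\end{remark}

\begin{question}
Can the leading forms in Theorem \ref{thm:log} be allowed to depend on $t$?
\end{question}

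\subsection{Polars}

Let $V$ be a vector space of dimension $m$; for Theorems \ref{thm:main} and \ref{thm:log}, $m=n+1$. For a polynomial $G$ on $V$, write
\[
G(x+y)=\sum_j G_j(x,y),
\]
where the \emph{polar} $G_j$ is homogeneous of degree $j$ in $y$. The polars of $f_i$ and $G_i$ are denoted $f_{i,j}$ and $G_{i,j}$. Thus $f_{i,j}$ has bidegree $(d_i-j,j)$, and $G_{i,d_i}(x,y)=f_i(y)$. We call $f=(f_1,\dots,f_r)$ \emph{smooth} if its Jacobian matrix has rank $r$ at every nonzero common zero over $\kk$.

\subsection{Split systems}

For a list of variables $u=(u_1,\dots,u_N)$, put
\[
R(u)=\kk[u]/(u_1^p,\dots,u_N^p).
\]
This graded ring does not depend on the choice of linear coordinates, and the derivations $\partial/\partial u_l$ act on it. Its top degree is $N(p-1)$, and every nonzero ideal contains the monomial of top degree. Also $R(u,v)=R(u)\otimes R(v)$.

\begin{definition}\label{def:split}
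For polynomials $h=(h_1,\dots,h_s)$ in $u$ without constant terms, put
\[
[h]=(h_1\cdots h_s)^{p-1}\in R(u).
\]
The system $h$ is \emph{split} if $[h]\ne0$.

Let $\cQ_e(f)$ be the system of all coefficients of the polynomials $f_i(\xi_0+\xi_1t+\dots+\xi_et^e)$, in the vector variables $\xi_0,\dots,\xi_e\in V$. We call $f$ \emph{totally split} if $\cQ_e(f)$ is split for every $e\ge0$.
\end{definition}

For a regular sequence, splitness is Fedder's criterion for $F$-purity \cite{Fedder}. The system $\cQ_e(f)$ defines the space of quasi-maps of degree $e$ from $\PP^1$ to $X$.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:log}}

We outline the argument here. The link with arithmetic is a form of the Chevalley--Warning argument, or of the Combinatorial Nullstellensatz \cite{Alon}; compare \cite{Knutson}.

\begin{obs}[See Proposition \ref{prop:zero}]
A system of equations over $\FF_q$ has a solution if its leading forms, for some positive weights, are split.
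\end{obs}

Splitness can be checked over $\kk$ and after degeneration. Degenerating rational curves to chains of lines, we prove that $f$ is totally split (Section \ref{sec:chain}). To pass through a prescribed point, we attach a short chain that ends at this point. The difficulty is that the number of attached chains is unbounded, while they all meet one component whose marked points cannot be moved. We get around this with an injectivity statement.

\begin{obs}[See Proposition \ref{prop:gluing}]
Multiplication by the class of an attached chain is injective in low degrees. Its kernel therefore vanishes on a linear subspace $V'\subset V$ that does not depend on the point. Any number of chains may be attached, provided that $f|_{V'}$ is totally split.
\end{obs}

We obtain injectivity by differentiating a minimal relation. This device comes from the study of $F$-pure thresholds of graded hypersurfaces, see Bhatt and Singh \cite{BS}.

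\section{Split systems and the Jacobian map}

\subsection{Split systems have zeros}

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item An invertible linear change of the $h_a$ multiplies $[h]$ by a nonzero scalar.
\item Give the variables real weights. Suppose that $h_a=h_a'+(\text{terms of larger weight})$, with $h_a'$ weighted homogeneous. If $h'$ is split, so is $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h_a^p=0$ in $R(u)$, there is a homomorphism $R(z_1,\dots,z_s)\to R(u)$ with $z_a\mapsto h_a$. The element $[h]$ is the image of a generator of the top degree piece, which gives (1). For (2), the ring $R(u)$ is graded by the weights, and $[h']$ is a graded component of $[h]$.
\end{proof}

\begin{proposition}\label{prop:zero}
Give the variables $u$ positive weights. Let $\Phi_1,\dots,\Phi_s\in\FF_q[u]$, and suppose that $\Phi_a=h_a+(\text{terms of smaller weight})$, with $h_a$ weighted homogeneous of positive weight. If $h$ is split, the $\Phi_a$ have a common zero in $\FF_q^N$.
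\end{proposition}

\begin{proof}
Put $H=h_1\cdots h_s$ and $\fm=(u_1,\dots,u_N)$. We claim that $H^{Q-1}\notin\fm^{[Q]}$ for every power $Q>1$ of $p$. For $Q=p$ this is the hypothesis. If it holds for $Q$, flatness of Frobenius gives
\[
(\fm^{[pQ]}:H^{p(Q-1)})=(\fm^{[Q]}:H^{Q-1})^{[p]}\subset\fm^{[p]}.
\]
So $H^{p-1}$ is not in this ideal, which is the claim for $pQ$.

Hence $H^{q-1}$ contains a monomial with all exponents at most $q-1$. It occurs in $P=\prod_a(1-\Phi_a^{q-1})$, and has the largest weight there. Each substitution $u_l^q\mapsto u_l$ lowers the weight, so this monomial survives in the reduced form of $P$. Therefore $P$ is a nonzero function on $\FF_q^N$. It is the indicator function of the common zeros.
\end{proof}

\subsection{Differentiating a relation}

Let $h_1,\dots,h_s$ be forms in $u$ of degrees $\delta_1,\dots,\delta_s\ge1$, and put $\delta=\sum\delta_a$. Let $y=(y_1,\dots,y_m)$ be some of the variables. The \emph{Jacobian map} is
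\[
R(u)^s\to R(u)^m,\qquad (b_a)_a\mapsto\Big(\sum_a b_a\,\partial h_a/\partial y_l\Big)_l.
\]
A tuple $(b_a)$ has \emph{degree $\nu$} if each $b_a$ is homogeneous of degree $\nu-\delta_a$.

\begin{definition}
The system $h$ is \emph{$\nu$-injective} in $y$ if the Jacobian map kills no nonzero tuple of degree at most $\nu$.
\end{definition}

This is an open condition on the coefficients of $h$. It is unchanged when the $h_a$ are rescaled.

\begin{lemma}\label{lem:derivative}
Suppose that $h$ is $\nu$-injective in $y$. Let $b\in R(u)$ be nonzero, homogeneous and independent of $y$. If $\deg b+(p-1)\delta\le\nu$, then $b\,[h]\ne0$.
\end{lemma}

\begin{proof}
Otherwise choose $\kappa\in\{0,\dots,p-1\}^s$, minimal for the product order, with $b\prod h_a^{\kappa_a}=0$. Then $\kappa\ne0$. Put $b_a=0$ if $\kappa_a=0$, and
\[
b_a=\kappa_a\,b\,h_a^{\kappa_a-1}\prod_{a'\ne a}h_{a'}^{\kappa_{a'}}
\]
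otherwise. By minimality the tuple $(b_a)$ is nonzero, and its degree is at most $\nu$. Differentiating the relation in each $y_l$ shows that the Jacobian map kills it, a contradiction.
\end{proof}

\begin{lemma}\label{lem:degeneracy}
Assume $\delta_a\le d\le p$ for all $a$. Let $\Sigma\subset\AA^N$ be the locus where the matrix $(\partial h_a/\partial y_l)$ has rank less than $s$. If $\dim\Sigma\le N-\gamma$ for an integer $2\le\gamma\le N$, then $h$ is $(\gamma(p-d+1)-\delta)$-injective in $y$.
\end{lemma}

\begin{proof}
Let $C$ be the graded $\kk[u]$-module with generators $e_a$ of degree $-\delta_a$ and relations $\sum_a(\partial h_a/\partial y_l)e_a$. Its support is the cone $\Sigma$. A nonzero tuple of degree $\nu$ killed by the Jacobian map defines a nonzero homomorphism $C\to R(u)$ that raises degrees by $\nu$. The image contains the monomial of top degree. Hence $C\otimes R(u)$ is nonzero in degree $N(p-1)-\nu$.

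We now bound the degrees of $C\otimes R(u)$. Choose linear coordinates so that $\Lambda=\{u_{\gamma+1}=\dots=u_N=0\}$ meets $\Sigma$ at most in the origin. On $\PP(\Lambda)=\PP^{\gamma-1}$, the relations give a surjection $\cO(1)^m\to\cE=\bigoplus\cO(\delta_a)$. Taking $s+\gamma-1$ general linear combinations of them, we still have a surjection $\cF=\cO(1)^{s+\gamma-1}\to\cE$. The Buchsbaum--Rim complex \cite[A2.6]{Eisenbud} is then an exact sequence
\[
0\to\cF_\gamma\to\dots\to\cF_2\to\cF\to\cE\to0
\]
of sums of line bundles, with $\cF_\gamma=\det\cF\otimes\det\cE^\vee\otimes(\operatorname{Sym}^{\gamma-2}\cE)^\vee$.

Let $\ell\ge\delta+\gamma(d-2)$. Every summand of $\cF_\gamma(\ell)$ has degree at least
\[
\ell+(s+\gamma-1)-\delta-(\gamma-2)d\ge1-\gamma,
\]
so $H^{\gamma-1}(\cF_\gamma(\ell))=0$. Line bundles on $\PP^{\gamma-1}$ have no intermediate cohomology, so $H^0(\cF(\ell))\to H^0(\cE(\ell))$ is onto. That is, $C/(u_{\gamma+1},\dots,u_N)C$ vanishes in all such degrees $\ell$.

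By Nakayama's lemma, $C$ is generated over $\kk[u_{\gamma+1},\dots,u_N]$ in degrees less than $\delta+\gamma(d-2)$. Therefore
\[
N(p-1)-\nu<\delta+\gamma(d-2)+(N-\gamma)(p-1),
\]
which says that $\nu>\gamma(p-d+1)-\delta$.
\end{proof}

\subsection{Polars of a smooth complete intersection}

For a polynomial $P(x,y)$ on $V\times V$, let $Z(P)$ be the common zero locus of the $\partial P/\partial y_l$. We use the following standard fact. If $P=P'+(\text{terms of smaller weight})$, for positive integer weights and $P'$ weighted homogeneous, then $\dim Z(P)\le\dim Z(P')$. Indeed, the closure of $Z(P)$ in the weighted projective space meets the hyperplane at infinity inside the locus defined by the $\partial P'/\partial y_l$.

\begin{lemma}\label{lem:polar}
Let $f$ be smooth and $p\ge d$. Then $\dim Z(P)\le m+r$ in each of the following cases:
\begin{enumerate}
\item $P=\sum\lambda_{ij}f_{i,j}(x,y)$, summed over $1\le j\le d_i$, with $\lambda\ne0$;
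\item $P=\sum\lambda_{ij}f_{i,j}(x,y)+P_0(y)$, summed over $1\le j<d_i$, with $\lambda\ne0$ and $\deg P_0\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $x$ weight $d+1$ and $y$ weight $1$. The weight of $f_{i,j}$ determines $d_i$ and $j$, and in case (2) it exceeds the weights in $P_0$. So we may replace $P$ by a single polar $\phi_j(x,y)$ with $j\ge1$, where $\phi$ is a nontrivial linear combination of those $f_i$ having one degree $d'$.

The gradient of $\phi_j$ in $y$ is the polar $(\nabla\phi)_{j-1}(x,y)$. On the diagonal it equals $\binom{d'-1}{j-1}\nabla\phi(x)$, and the binomial coefficient is nonzero because $d'\le p$. Since $f$ is smooth, the cone $\{\nabla\phi=0\}$ meets $\{f_1=\dots=f_r=0\}$ only at the origin, so it has dimension at most $r$. Thus the cone $Z(\phi_j)$ meets a linear subspace of codimension $m$ in dimension at most $r$.
\end{proof}

\section{Reduction to chains of lines via degeneration}\label{sec:chain}

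\subsection{The degeneration}

Put
\[
L(x,y)=\big[(f_{i,j}(x,y))_{1\le i\le r,\ 1\le j\le d_i}\big]\in R(x,y),
\]
and
\[
P_e(f)=[f(\xi_0)]\,L(\xi_0,\xi_1)\cdots L(\xi_{e-1},\xi_e)\in R(\xi_0,\dots,\xi_e).
\]
The factors of $P_e(f)$ are the equations of a chain of $e$ lines on $X$.

\begin{lemma}\label{lem:chain}
If $P_e(f)\ne0$, then $\cQ_e(f)$ is split.
\end{lemma}

\begin{proof}
Give $\xi_a$ weight $a^2$. The constant term of $f_i(\sum\xi_at^a)$ is $f_i(\xi_0)$. Consider the coefficient of $t^{d_ia+j}$, with $0\le a<e$ and $1\le j\le d_i$. Each of its monomials involves $d_i$ indices with sum $d_ia+j$. The sum of their squares is smallest exactly when $d_i-j$ of them equal $a$ and $j$ of them equal $a+1$. These monomials make up $f_{i,j}(\xi_a,\xi_{a+1})$. Now apply Lemma \ref{lem:formal}(2).
\end{proof}

\subsection{Smooth complete intersections}

\begin{proposition}\label{prop:smooth-split}
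If $f$ is smooth, $p\ge d$ and $m\ge\frac72\rho\Delta$, then $f$ is totally split.
\end{proposition}

\begin{proof}
The system defining $L(x,y)$ has $s=\sum d_i$ members and total degree $\delta=\Delta$. Its degeneracy locus $\Sigma$ is the union of the sets $Z(P)$ in Lemma \ref{lem:polar}(1), over $\lambda\in\PP^{s-1}$. So $\Sigma$ has codimension at least
\[
\gamma=m-r-s+1\ge\tfrac{11}{4}\rho\Delta
\]
in $V\times V$. Since
\[
\gamma(p-d+1)-\Delta\ge\tfrac{11}{4}(p-1)\Delta-\Delta\ge\tfrac34(p-1)\Delta+(p-1)\Delta,
\]
Lemmas \ref{lem:derivative} and \ref{lem:degeneracy} show that multiplication by $L(x,y)$ is injective on the elements of $R(x)$ of degree at most $\frac34(p-1)\Delta$.

In particular $L\ne0$. Its factor $[f(y)]$ is then nonzero, so $P_0(f)\ne0$. The element $P_e(f)$ is homogeneous in $\xi_e$, of degree at most
\[
(p-1)\sum_i d_i(d_i+1)/2\le\tfrac34(p-1)\Delta.
\]
Expanding it in the monomials of $\xi_0,\dots,\xi_{e-1}$, we see that $P_e(f)\ne0$ implies $P_{e+1}(f)\ne0$. Lemma \ref{lem:chain} concludes.
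\end{proof}

\subsection{General complete intersections}

Consider the following forms in the $\Delta$ variables $z_{i\nu l}$, where $1\le i\le r$ and $1\le\nu,l\le d_i$:
\begin{equation}\label{equ:flat}
f_i^\flat=\sum_{\nu=1}^{d_i}\prod_{l=1}^{d_i}z_{i\nu l}.
\end{equation}

\begin{proposition}\label{prop:general-split}
Let $m\ge\Delta$, and let $p$ be arbitrary. The tuples $f$ with $P_e(f)\ne0$ for all $e$ form an open subset of the parameter space. It is defined over $\FF_p$ and contains $f^\flat$.
\end{proposition}

\begin{proof}
Let $K_e\subset R(\xi_0)$ be the kernel of multiplication by $L(\xi_0,\xi_1)\cdots L(\xi_{e-1},\xi_e)$, with $K_0=0$. These subspaces increase, and
\[
K_{e+1}=\{b\in R(x): b\,L(x,y)\in R(x)\otimes K_e\}.
\]
So the sequence is constant as soon as two consecutive terms agree, and in any case from $e=p^m=\dim R(x)$ on. The condition in the statement is therefore the single open condition $P_{p^m}(f)\ne0$.

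It remains to treat $f^\flat$. The forms $f_i^\flat$ have disjoint variables, so we may assume $r=1$ and drop the index $i$. Put $\epsilon_{\nu l}=1$ if $l\le\nu$, and $\epsilon_{\nu l}=0$ otherwise. Give the coordinate $z_{\nu l}(a)$ of $\xi_a$ the weight $(a-\epsilon_{\nu l}+\nu/d)^2$.

A monomial in the coefficient of $t^k$ in $f^\flat(\sum\xi_at^a)$ has the form $\prod_lz_{\nu l}(a_l)$, with $\sum a_l=k$. The numbers $a_l-\epsilon_{\nu l}+\nu/d$ also sum to $k$. So the weight is at least $k^2/d$, with equality exactly when
\[
a_l=(k-\nu)/d+\epsilon_{\nu l}\quad\text{for all }l.
\]
For each $0\le k\le de$, this singles out one monomial. Its indices $a_l$ differ by at most one, so it occurs in the factor of $P_e(f^\flat)$ that corresponds to $k$. These monomials are squarefree. They have disjoint variables, because $k=d(a_l-\epsilon_{\nu l})+\nu$ is determined by any one of the variables. By Lemma \ref{lem:formal}(2), $P_e(f^\flat)\ne0$.
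\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Take $f$ in the open set of Proposition \ref{prop:general-split}, and substitute $x=\sum_{a=0}^h\xi_at^a$. Then $G_i(x)$ has degree at most $d_ih$ in $t$. The parts of degree $d_i$ in $\xi$ of its coefficients, for all $i$, form the system $\cQ_h(f)$. This system is split by Lemma \ref{lem:chain}, and Proposition \ref{prop:zero} gives a solution.
\end{proof}

\begin{remark}\label{rem:sharp}
If $\cQ_e(f)$ is split, a comparison of degrees gives $\sum d_i(d_ie+1)\le m(e+1)$. So no tuple in fewer than $\Delta$ variables is totally split.
\end{remark}

\section{Reduction to a linear section}

\subsection{Good points}

Let $G_1,\dots,G_r$ be polynomials on $V$ over $\kk$, with leading forms $f_1,\dots,f_r$, and let $c$ be a common zero. Consider the following system of forms in $(\xi,y)\in V\times V$:
\[
\cH_c:\qquad G_{i,j}(c,y)\quad(1\le j\le d_i),\qquad f_{i,j}(\xi,y)\quad(1\le j<d_i).
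\]
When $G=f$ and $f(\xi)=0$, these equations say that $y$ is joined by lines on $X$ to both $c$ and $\xi$. The number of members and the total degree satisfy
\begin{equation}\label{equ:size}
s=\sum(2d_i-1)\le\tfrac34\Delta,\qquad \delta=\sum\tfrac12(3d_i^2-d_i)\le\tfrac32\Delta.
\end{equation}

\begin{definition}
For an integer $\mu$, the point $c$ is \emph{$\mu$-good} if $\cH_c$ is $(p-1)(\mu+\frac32\Delta)$-injective in $y$.
\end{definition}

This is an open condition on $(G,c)$, defined over $\FF_p$. When $G=f$, scaling $c$ rescales the members of $\cH_c$, so we may speak of $\mu$-good points of $X$.

\begin{lemma}\label{lem:kernel}
Let $c$ be $\mu$-good, and let $V'\subset V$ be any subspace of dimension $\mu$. The kernel of the multiplication map $[\cH_c]:R(\xi)\to R(\xi,y)$ lies in the ideal generated by the linear forms that vanish on $V'$.
\end{lemma}

\begin{proof}
The kernel is graded. By Lemma \ref{lem:derivative}, it is zero in degrees at most $(p-1)\mu$. The quotient of $R(\xi)$ by the ideal in question is zero in all larger degrees.
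\end{proof}

\subsection{The gluing construction}

Fix $e\ge0$. For each $i$, let $G_i$ be a polynomial in $x\in V$ whose part of degree $d_i$ is $f_i\in\FF_q[x]$, and whose part of degree $a<d_i$ has coefficients in $H^0(\PP^1_{\FF_q},\cO((d_i-a)e))$. Thus $G_i$ maps $V\otimes H^0(\cO(e))$ to $H^0(\cO(d_ie))$. At a geometric point $\theta\in\PP^1$, a trivialization of $\cO(1)$ turns $G_i$ into a polynomial over $\kk$ with leading form $f_i$.

\begin{proposition}\label{prop:gluing}
Suppose that $f|_{V'}$ is totally split for some subspace $V'\subset V\otimes\kk$ of dimension $\mu$. Let $S\subset\PP^1_{\FF_q}$ be a reduced subscheme of degree $k\ge1$, with $e\ge3k-1$. Let $\bar c\in V\otimes H^0(S,\cO(e))$ be a common zero of the $G_i$ that is $\mu$-good at every geometric point of $S$. Then $\bar c$ extends to a common zero in $V\otimes H^0(\PP^1_{\FF_q},\cO(e))$.
\end{proposition}

\begin{proof}
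Let $g$ be a binary form of degree $k$ that defines $S$. Lift $\bar c$ to $c\in V\otimes H^0(\cO(e))$. Choose a subspace $Y\subset H^0(\cO(e-k))$ that restricts isomorphically onto $H^0(S,\cO(e-k))$. We look for a solution
\[
x=c+gy+g^2\xi,\qquad y\in V\otimes Y,\quad \xi\in V\otimes H^0(\cO(e-2k)).
\]
Give the coordinates of $y$ weight $2$, and those of $\xi$ weight $3$.

\smallskip
\emph{Step 1: the leading forms.}
Filter $H^0(\cO(d_ie))$ by divisibility by $g^j$, for $0\le j\le2d_i$, and choose a splitting over $\FF_q$. The $j$-th piece is $H^0(S,\cO(d_ie-jk))$ for $j<2d_i$, and $H^0(\cO(d_i(e-2k)))$ for $j=2d_i$. The equation $G_i(x)=0$ says that the component of $G_i(x)$ in each piece vanishes. The component for $j=0$ is $G_i(\bar c)$, which is zero.

The term of $G_i(x)$ of degree $\beta$ in $y$ and $\beta'$ in $\xi$ has $\beta+\beta'\le d_i$, and it is divisible by $g^{\beta+2\beta'}$. So it contributes to the $j$-th piece only if $\beta+2\beta'\le j$. Its weight satisfies
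\[
2\beta+3\beta'\le2(\beta+2\beta'),\qquad 2\beta+3\beta'=(\beta+\beta')+(\beta+2\beta').
\]
Hence the largest possible weight in the $j$-th piece occurs only for $(\beta,\beta')=(j,0)$ when $j\le d_i$, and only for $(\beta,\beta')=(2d_i-j,j-d_i)$ when $j\ge d_i$. In both cases $\beta+2\beta'=j$. The parts of largest weight are therefore
\[
\begin{array}{ll}
G_{i,j}(c,y)|_S & \text{for } 1\le j\le d_i,\\[2pt]
f_{i,2d_i-j}(\xi,y)|_S & \text{for } d_i<j<2d_i,\\[2pt]
f_i(\xi) & \text{for } j=2d_i.
\end{array}
\]
By Proposition \ref{prop:zero}, it suffices to show that their coordinates form a split system.

\smallskip
\emph{Step 2: splitness.}
We work over $\kk$. Let $\theta_1,\dots,\theta_k$ be the points of $S$, and put $y_a=y(\theta_a)$ and $\eta_a=\xi(\theta_a)$. The $y_a$ form a coordinate system for $y$. Since $e-2k\ge k-1$, the $\eta_a$ are part of a coordinate system $(\eta_1,\dots,\eta_k,\zeta)$ for $\xi$. By Lemma \ref{lem:formal}(1), we must show that
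\begin{equation}\label{equ:product}
[\cQ_{e-2k}(f)]\cdot\prod_{a=1}^k[\cH_{c(\theta_a)}](\eta_a,y_a)\ne0.
\end{equation}

The first factor lies in $R(\xi)=R(\eta_1)\otimes\dots\otimes R(\eta_k)\otimes R(\zeta)$. Multiplication by the remaining factors is the tensor product of the $k$ linear maps $R(\eta_a)\to R(\eta_a,y_a)$ and the identity of $R(\zeta)$. Its kernel is the sum of the ideals generated by the $k$ individual kernels. By Lemma \ref{lem:kernel}, it lies in the ideal of $R(\xi)$ generated by the linear forms that vanish on $V'\otimes H^0(\cO(e-2k))$. Modulo this ideal, the first factor becomes $[\cQ_{e-2k}(f|_{V'})]$, which is nonzero. This proves \eqref{equ:product}.
\end{proof}

\subsection{Good points on smooth complete intersections}

\begin{proposition}\label{prop:good-smooth}
Let $X$ be as in Theorem \ref{thm:main}(1), and put $\mu=\lceil\frac72\rho\Delta\rceil$. Then $f|_{V'}$ is totally split for a general subspace $V'$ of dimension $\mu$. The points of $X$ that are not $\mu$-good form a closed subset $B\subsetneq X$ with $\dim B<9\rho^2\Delta$.
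\end{proposition}

\begin{proof}
The first statement follows from Bertini's theorem and Proposition \ref{prop:smooth-split}.

Put $\sigma=\lceil\frac{15}{2}\rho^2\Delta\rceil$. As $\Delta\ge4$, we have $\mu\le\frac{15}4\rho\Delta$ and $\sigma\le\frac{31}4\rho^2\Delta\le m-r$. Call $c\in V$ \emph{special} if, for some $j\ge1$ and some nonzero $\lambda=(\lambda_i)_{d_i\ge j}$, the gradient in $y$ of $\sum_i\lambda_if_{i,j}(c,y)$ vanishes on a subset of $V$ of dimension greater than $m-\sigma$. By Lemma \ref{lem:polar}(1), the triples $(c,y,[\lambda])$ at which this gradient vanishes form a set of dimension at most $m+2r-1$. So the special points form a set of dimension at most $\sigma+2r-2$. Since
\[
\sigma+3r-2<9\rho^2\Delta\le m,
\]
it suffices to show that a common zero $c$ that is not special is $\mu$-good.

Let $P$ be a nontrivial linear combination of the members of $\cH_c$. If it involves some $f_{i,j}(\xi,y)$, then $\dim Z(P)\le m+r$ by Lemma \ref{lem:polar}(2). Otherwise $P$ depends only on $y$. Passing to its terms of largest $j$ gives $\dim Z(P)\le2m-\sigma$. So the degeneracy locus of $\cH_c$ has codimension at least $\gamma=\sigma-s+1$. By \eqref{equ:size},
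\[
\gamma\ge\tfrac{15}2\rho^2\Delta-\tfrac34\Delta\ge\rho(\mu+3\Delta).
\]
Hence $\gamma(p-d+1)-\delta\ge(p-1)(\mu+\frac32\Delta)$, and Lemma \ref{lem:degeneracy} applies.
\end{proof}

\subsection{Good points in arbitrary characteristic}

When $p<d$, Lemma \ref{lem:degeneracy} is not available, and we construct one example instead. We need two standard facts about linear spaces of matrices. The first goes back to Flanders \cite{Flanders}.

\begin{lemma}\label{lem:rank}
Let $W$ be a finite dimensional space of linear maps $K\to K^*$ between finite dimensional spaces over $\FF_p$. Let $A\in W\otimes\kk$ have the largest rank $\varrho$. Then:
\begin{enumerate}
\item every member of $W\otimes\kk$ maps $\ker A$ into $\operatorname{im}A$;
\item some member of $W$ has rank at least $\varrho/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A'$ induced a nonzero map $\ker A\to\operatorname{coker}A$, then $A+\lambda A'$ would have rank greater than $\varrho$ for general $\lambda\in\kk$. This gives (1).

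For (2), take a $\varrho\times\varrho$ minor that is a nonzero polynomial on $W$. It has degree $\varrho$, and it vanishes to order at least $\varrho-\operatorname{rank}A'$ at $A'$. The average order of vanishing on $W$ of a nonzero polynomial of degree $\varrho$ is at most $\varrho/p$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.
\end{proof}

\begin{proposition}\label{prop:good-general}
Let $m\ge120\,p\,r\,\Delta$. There is a dense open subset of the parameter space, defined over $\FF_p$ and having an $\FF_p$-point, whose members $f$ have the following properties:
\begin{enumerate}
\item $f|_{V'}$ is totally split for a coordinate subspace $V'$ of dimension $\Delta$;
\item $X$ has a $\Delta$-good point over $\kk$;
\item $X$ is a geometrically integral complete intersection.
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition \ref{prop:general-split} gives an open condition that implies (1), and condition (3) is open. At a good point the linear forms $f_{i,1}(c,y)$ are independent, so the universal family is smooth over the parameter space there. Hence (2) is open too. It remains to find one tuple over $\FF_p$ that satisfies all three conditions.

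\smallskip
\emph{Step 1: the shape of the example.}
Put $N=3(p-1)\Delta$ and $T=32rN$. Use one variable $x_0$, two lists $x'$ and $x''$ of $3N$ variables each, variables $v_1,\dots,v_T$, and the $\Delta$ variables $z$ of \eqref{equ:flat}. Their number is at most $39rN\le m$. Put
\[
f_i=f_i^\flat(z)+\sum_{l=1}^Tv_l\,\phi_{il}(x_0,x',x''),
\]
where the forms $\phi_{il}$ of degree $d_i-1$ are to be chosen.

Restriction to the $z$-coordinates gives $f^\flat$, so (1) holds. Each polynomial $f_i^\flat-\lambda$, with $\lambda\in\kk$, is irreducible: it is linear in $z_{i11}$, with coprime coefficients. So the cone over $X$ is flat over the space of the variables other than $z$, with geometrically integral fibers of codimension $r$. This gives (3).

Let $c\in X$ be the coordinate point of $x_0$. We will make $\cH_c$ $N$-injective, which gives (2). In its Jacobian matrix, keep only the $T$ columns given by the $v$-coordinates of $y$. Set all variables to zero, except for the $x'$-coordinates $\xi'$ of $\xi$ and the $x''$-coordinates $y''$ of $y$. It suffices to make this smaller matrix injective on tuples of degree at most $N$ over $R=R(\xi',y'')$. Indeed, a nonzero tuple killed by the original matrix yields one killed by the smaller matrix: take the coefficient of a monomial of lowest degree in the discarded variables.

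The entries of column $l$ are now as follows.
\begin{itemize}
\item In the row of $f_{i,j}(c,y)$: the part of degree $j-1$ of $\phi_{il}(1,0,y'')$.
\item In the row of $f_{i,j}(\xi,y)$, with $j<d_i$: the part of bidegree $(d_i-j,j-1)$ of $\phi_{il}(0,\xi',y'')$.
\end{itemize}
These involve disjoint sets of coefficients of $\phi_{il}$. So the columns are arbitrary elements of $W=\bigoplus_aW_a$, where $W_a$ is the space over $\FF_p$ of all forms in $(\xi',y'')$ of a certain bidegree, of total degree $\delta_a-1$.

\smallskip
\emph{Step 2: an expansion estimate.}
Let $M\subset R$ be a subspace of elements of degree less than $N$. We claim that the span of the products of $M$ with the variables $\xi'$ has dimension at least $2\dim M$, and likewise for $y''$.

Fix a monomial order. There are $\dim M$ leading monomials of elements of $M$. Each can be multiplied by at least $2N$ variables of $\xi'$ that do not divide it, and the result is a leading monomial of the span. Each result arises in at most $N$ ways. This proves the claim. Iterating it, we get
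\begin{equation}\label{equ:expansion}
\dim(W_a\cdot M)\ge2^{\delta_a-1}\dim M
\end{equation}
whenever the elements of $M$ have degree at most $N-\delta_a$.

\smallskip
\emph{Step 3: choosing the columns.}
Let $K$ be a subspace, defined over $\FF_p$, of the span of the tuples of degree at most $N$. Each element of $W$ defines a map $K\to R$. Let $A$ be such a map of largest rank $\varrho$ over $\kk$, and let $M_a$ be the projection of $\ker A$ to the $a$-th entry. By Lemma \ref{lem:rank}(1), $W_a\cdot M_a\subset\operatorname{im}A$. So \eqref{equ:expansion} gives
\[
\dim\ker A\le\sum_a\dim M_a\le\varrho\sum_a2^{1-\delta_a}\le3r\varrho.
\]
The last inequality holds because each $i$ contributes $\sum_{j=1}^{d_i}2^{1-j}+(d_i-1)2^{1-d_i}<3$ to the sum. Thus $\varrho\ge\dim K/(4r)$. By Lemma \ref{lem:rank}(2), some column over $\FF_p$ has a kernel on $K$ of dimension at most $(1-\frac1{8r})\dim K$.

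We start with the span of all tuples of degree at most $N$. Its dimension is at most
\[
s\binom{7N}{N}\le N(7\exp(1))^N<\exp(4N).
\]
Choose the columns one at a time, each time taking for $K$ the common kernel of the previous ones. Since $(1-\frac1{8r})^T\le\exp(-4N)$, the common kernel of all $T$ columns is zero.
\end{proof}

\subsection{The interpolation theorems}

In case (2) of Theorem \ref{thm:main}, \emph{general} refers to the open set of Proposition \ref{prop:good-general}, and we put $\mu=\Delta$. In case (1) we take $\mu$ from Proposition \ref{prop:good-smooth}. In both cases $X$ is geometrically integral, it has a $\mu$-good point, and $f$ is totally split on a subspace of dimension $\mu$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B$ be the set of points that are not $\mu$-good. It is a proper closed subset defined over $\FF_q$, and Proposition \ref{prop:good-smooth} bounds its dimension in case (1).

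Given $S\to X\smallsetminus B$, put $e=3\deg S-1$. Choose homogeneous coordinates at each point of $S$ to obtain a nowhere vanishing $\bar c\in V\otimes H^0(S,\cO(e))$. Proposition \ref{prop:gluing}, with $G=f$, extends $\bar c$ to a tuple of binary forms of degree $e$ on which the $f_i$ vanish. Their common factor does not vanish on $S$. Removing it gives the required morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $\cB$ be the closed set of points $(\theta,c)\in\cU$ such that $c$ is not $\mu$-good for the equations $G_i(\theta;x)$.

Fix $\theta\in\AA^1(\kk)$. The homogenized equations define a complete intersection $\overline{\cU}_\theta\subset\PP^{n+1}$ whose hyperplane section at infinity is $X$. Every component meets this hyperplane, and $\overline{\cU}_\theta$ is smooth at the generic point of $X$. So $\overline{\cU}_\theta$ is integral. The forms $G_{i,j}(c,y)$, homogenized in $c$, specialize to $f_{i,j}(c,y)$ at infinity. Goodness is therefore an open condition on $\overline{\cU}_\theta$ that restricts to goodness on $X$. It holds somewhere on $X$, hence somewhere on $\cU_\theta$. Thus $\cB$ contains no fiber.

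Let $\deg g\ge1$, which we may assume after imposing one more good point, or else use Proposition \ref{prop:zero} as in the proof of Theorem \ref{thm:exact}. Put $e=\max(h,3\deg g-1)$. The coefficients of the terms of degree $a<d_i$ in $G_i$ are sections of $\cO((d_i-a)e)$. Proposition \ref{prop:gluing}, with $S=\{g=0\}$, gives the lift. For constant $g$, the second alternative gives the stated degree bound $h$, because $f$ is totally split along with $f|_{V'}$.

Finally, suppose that all polynomial solutions lie in a proper closed subset of the generic fiber, and let $\mathcal Z\subset\cU$ be its closure. The sets $\mathcal Z_\theta\cup\cB_\theta$ are proper closed subsets of the geometrically integral varieties $\cU_\theta$, and all their degrees are bounded. By the Lang--Weil estimate \cite{LW}, for a closed point $\theta$ of large degree, $\cU_\theta$ has a point over the residue field of $\theta$ outside $\mathcal Z_\theta\cup\cB_\theta$. This point lifts to a polynomial solution, a contradiction.
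\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
For each of the given points, choose a closed point of $\PP^1$ whose residue field contains its residue field. These can be chosen distinct. Theorem \ref{thm:main} then gives the first statement.

Theorem \ref{thm:log}, with $G=f$, shows that the $\FF_q(t)$-points are dense in the cone over $X$, hence in $X$. This settles every field $L$ that is transcendental over $\FF_q$. An infinite algebraic extension contains arbitrarily large finite fields, and the Lang--Weil estimate applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
The affine variety $U=\{f_1=\dots=f_{r-1}=0,\ f_r=1\}$ is finite and surjective over $Y\smallsetminus D$. Its equations do not involve $t$, so the set $\cB$ constructed in the proof of Theorem \ref{thm:log} is $\AA^1\times B'$, for a closed subset $B'\subsetneq U$. Given closed points outside the image of $B'$, lift them to $U$. Choose distinct closed points of $\AA^1$ with large enough residue fields, and apply Theorem \ref{thm:log}.
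\end{proof}

\end{document}
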